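\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tsum}{\textstyle\sum}

\begin{document}

\title{KSBA deformations of klt surface pairs}
\author{Claude}
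\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that KSBA deformations of klt surface singularities, with arbitrary real boundary coefficients, are unobstructed over normal bases. Thus their deformation spaces have smooth normalization. The same holds for the moduli stacks of log Fano pairs whose general underlying surface is del~Pezzo. For pairs $(S,dD)$ we give a finite test for smoothability and enumerate the smoothing components.
\end{abstract}

\maketitle

\tableofcontents

A quotient singularity contributes no local obstruction to the moduli space of stable surfaces. Its KSB deformations, those for which the canonical class stays $\Q$-Cartier, come from equivariant deformations of a Du~Val singularity.

For a pair $(S,\Delta=\sum a_iD_i)$, the moduli problem asks only that $K_S+\Delta$ stay $\R$-Cartier. These are the {\it KSBA deformations.} Neither $K_S$ nor the $D_i$ need stay $\Q$-Cartier, and the $D_i$ may acquire embedded points or fail to be flat. So there is no index one cover to deform, and the deformation space is often singular.

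Koll\'ar \cite{Kol} enumerated its irreducible components when $\Delta$ is reduced, and determined the smoothings of $(S,dD)$ for $d>\frac56$. He works with the P-modifications of \cite{KSB}, and uses that the boundary on them is $d$ times a reduced curve. This fails for $d<\frac12$, and then the deformations of the P-modification with its boundary are themselves obstructed.

Here we treat all klt pairs, with no restriction on the coefficients. It turns out that normalizing the deformation space removes every obstruction.

\section{Normalization of KSBA deformation spaces}

We work with complex analytic germs; the definitions are in (\ref{fam.defn}). The $a_i$ are positive real numbers and the $D_i$ are effective $\Z$-divisors, which may be non-reduced.

\begin{thm}\label{main.thm}
Let $(S,\Delta=\sum a_iD_i)$ be a klt surface germ. Let $B$ be a smooth germ and $T\subset B$ a normal subgerm. Then every KSBA deformation of $(S,\Delta)$ over $T$ extends to a KSBA deformation over $B$.

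In particular, the reduced base $\Def_{\rm KSBA}(S,\Delta)$ of any versal KSBA deformation has smooth normalization.
\end{thm}

A KSBA deformation over a normal base is a {\it smoothing} if its general surface is smooth. Two smoothings are {\it in the same component} if they are pull-backs of a common one. This gives the usual smoothing components of a versal deformation (\ref{versal.say}), but does not require that one exist.

By a {\it T-singularity} we mean a smooth point, a Du~Val point, or $\C^2/\frac1{rn^2}(1,arn-1)$ with $(a,n)=1$ and $n>1$. A surface $Y$ with T-singularities has a crepant {\it M-modification} $Y^M\to Y$. It resolves the Du~Val points and replaces each point of the last type by $r$ points $\C^2/\frac1{n^2}(1,an-1)$; see \cite{BC}.

\begin{defn}\label{antiP.defn}
Let $(S,dD)$ be a klt surface germ. A proper, birational morphism $\pi:Y\to S$ is an {\it anti-P-modification} of $(S,dD)$ if
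\begin{enumerate}
\item $Y$ has only T-singularities and $-K_Y$ is $\pi$-ample,
\item $K_Y+dD_Y=\pi^*(K_S+dD)$ for an effective $\Z$-divisor $D_Y$, and
\item $D_Y$ is everywhere locally linearly equivalent to a multiple of $K_Y$.
\end{enumerate}
It is {\it minimal} if there is no $\Z$-divisor $C$ on $Y^M$ that is exceptional over $S$, is locally a multiple of $K_{Y^M}$, and satisfies $(C^2)=(K_{Y^M}\cdot C)=-1$.
\end{defn}

By (2), $Y$ extracts only divisors of discrepancy $\leq0$, and there are finitely many of these. Minimality is a question about vectors of square $-1$ in a negative definite lattice. So the minimal anti-P-modifications can be listed in finitely many steps.

\begin{thm}\label{comp.thm}
A klt surface germ $(S,dD)$ has a KSBA smoothing iff it has an anti-P-modification. Its smoothing components correspond bijectively to its minimal anti-P-modifications.
\end{thm}

There is also a global version of Theorem~\ref{main.thm}.

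\begin{thm}\label{fano.thm}
Let $\mathcal M$ be the reduced moduli stack of projective, klt surface pairs $(X,\sum a_iD_i)$ with $-(K_X+\sum a_iD_i)$ ample, the $a_i$ being fixed. Let $\mathcal Z\subset\mathcal M$ be an irreducible component whose general member has $-K_X$ ample. Then the normalization of $\mathcal Z$ is smooth.
\end{thm}

This applies to open substacks, so to the K-moduli stacks of such pairs. The $D_i$ need not be proportional to $-K_X$.

\begin{rems}{\ }
\begin{enumerate}
\item The normalization is needed. On $S=\C^2/\frac13(1,1)$ there are klt pairs with arbitrarily many smoothing components, although $\Def(S)$ is smooth. Likewise, $\mathcal M$ can have arbitrarily many branches at a point. See (\ref{many.exmp}).
\item The klt assumption is needed. Theorem~\ref{main.thm} fails for a log canonical pair on the same $S$; see (\ref{lc.exmp}).
\item With several coefficients, the smoothing components are still determined by modifications from a finite list (\ref{comp.cor}). We do not give a closed criterion for which of these occur.
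\end{enumerate}
\end{rems}

{\it Other results.} In a family of klt surface pairs over a normal base, every boundary divisor is flat, whatever its coefficient; see (\ref{flat.thm}). In (\ref{half.prop}) we list all smoothable lc pairs $(S,dD)$ with $\frac12<d<1$, a case that was left open in \cite{Kol}. Pairs with $d\leq\frac12$ that are lc but not klt remain unclassified.

\medskip

{\it Sketch of the proofs.} Start with a KSBA deformation $(\bS,\sum a_i\bD_i)\to T$. We construct a small modification $\bY\to\bS$, flat over $T$, on which $K$ and the $\bD_i$ are $\Q$-Cartier and $-K$ is nef. The MMP gives this over a resolution of $T$. It descends to $T$ because $T$ is normal and the crepant models of a klt pair have no moduli (\ref{flat.thm}).

The deformations of $\bY_0$ that keep these divisor classes $\Q$-Cartier are unobstructed. Thus $\bY$ extends to $B$, and it contracts to a deformation $\bS_B$ of $S$ (\ref{ext.prop}).

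It remains to lift the divisors themselves, and here the sign of $K$ matters. Since $-K$ is nef, $\bS_B$ carries an auxiliary boundary that makes it a klt family. Then every divisorial sheaf on $\bS_B$ is flat over $B$. A depth count shows that the equations of the $\bD_i$ lift (\ref{restr.cor}).

\medskip

{\it Earlier work.} For $\Delta=0$, Theorem~\ref{comp.thm} reduces to \cite[3.10]{KSB}. Its shape follows the correspondence between P-modifications and components of $\Def(S)$ in \cite[3.9]{KSB}. Modifications with T-singularities and negative canonical class occur in the study of antiflips \cite{HTU,TU}. Anti-P-resolutions were introduced by Akaike, Enokizono, Hattori and Koto \cite{AEHK} to study smoothings of pairs $(W,\frac12B)$. The name, and the idea of attaching such a modification to a 1-parameter smoothing of a pair, are theirs.

Over smooth bases, the results of Section~\ref{sheaf.sec} are variants of \cite{KNX} and \cite[3.1]{Xu}. That flips of projective, locally stable families descend to normal bases is due to \cite{ABIP} and \cite[4.6]{MZ}; we need a version for germs and for all divisorial sheaves. For smoothable del~Pezzo surfaces with boundary proportional to $-K_X$, the K-moduli stack itself is smooth by \cite[2.21]{ADL}.

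\section{Klt families}

A base $T$ is a reduced germ at a point $0$, with maximal ideal $\mm$. A space $X$ over $T$ is projective over a Stein germ, and we shrink it as needed. `General $t\in T$' refers to a dense, Zariski open subset of a small representative.

\begin{defn}\label{fam.defn}
Let $f:X\to T$ be flat, with $X_0$ an irreducible, normal surface. Let $X^{\rm sm}$ be the smooth locus of $f$; its complement is finite over $T$.

A {\it Mumford divisor} is a divisor $L$ on $X$ that is Cartier on $X^{\rm sm}$, and whose support does not contain $X_0$. It can be pulled back by any $T'\to T$. If $T$ is normal, then the Cartier condition is automatic by the Ramanujam--Samuel theorem; see \cite[4.4]{Kol-book}.

We call $(X,\Delta=\sum a_iD_i)\to T$ a {\it KSBA deformation} of $(X_0,\Delta_0)$ if the $D_i$ are effective Mumford divisors and $K_{X/T}+\Delta$ is $\R$-Cartier. It is a {\it klt family} if, in addition, $(X_0,\Delta_0)$ is klt. If $K_{X/T}$ is $\Q$-Cartier, then $f$ is a {\it KSB deformation.}

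The coefficient vectors for which $K_{X/T}+\sum a_iD_i$ is $\R$-Cartier form a rational affine subspace. So $(a_i)$ is a convex combination of nearby rational vectors in it.
\end{defn}

\begin{say}[Local and global cases]\label{cases.say}
We use klt families together with a morphism $p:X\to Z$ of one of 2 kinds.
\begin{itemize}
\item[(L)] $Z=X$ and $p$ is the identity.
\item[(G)] $Z=T$, $p=f$ is projective, $K_{X/T}+\Delta\sim_{\R}0$, and $\Delta$ is big over $T$.
\end{itemize}
\end{say}

\begin{say}[Facts from the MMP]\label{mmp.say}
We use Kawamata--Viehweg vanishing and the following. See \cite{Fuj,LM} for the analytic setting.
\begin{enumerate}
\item Let $H\subset X$ be a Cartier divisor. Then $(X,H+\Delta)$ is plt near $H$ iff $H$ is normal and $(H,\Delta|_H)$ is klt \cite[5.50--51]{KM}.
\item If $(X,\Delta)$ is klt and $L$ is a $\Q$-Cartier $\Z$-divisor, then $\OO_X(L)$ is Cohen--Macaulay \cite[5.25]{KM}.
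\item Let $(X,\Delta)$ be klt and projective over $Z$, with $K_X+\Delta\sim_{\R}0$ and $\Delta$ big over $Z$. Let $L$ be a Weil divisor that is linearly equivalent to an effective one, locally over $Z$. Then $X$ has a small $\Q$-factorialization, and an $L$-MMP over $Z$ ends with a model $X'$ on which $L'$ is semiample over $Z$ \cite{BCHM}. The direct images of $\OO_X(mL)$ and $\OO_{X'}(mL')$ on $Z$ agree for $m\geq0$.
\item A klt pair has only finitely many exceptional divisors of discrepancy $\leq0$ \cite[2.36]{KM}.
\end{enumerate}
\end{say}

\section{Divisorial sheaves in klt families}\label{sheaf.sec}

\begin{lem}\label{crep.lem}
Let $T$ be smooth and $h:X_1\to X_2$ a projective, birational morphism of normal spaces over $T$. Let $\Delta_1,\Delta_2$ be effective, with $K_{X_1}+\Delta_1=h^*(K_{X_2}+\Delta_2)$. Assume that one of the $(X_j,\Delta_j)\to T$ is a klt family.

Then both are klt families, both total spaces are klt pairs, and $h$ is an isomorphism at the generic point of the central fiber.
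\end{lem}

Proof. We use induction on $\dim T$. Let $H\subset T$ be a smooth hypersurface and $H_j\subset X_j$ its preimage. Say that $(X_i,\Delta_i)\to T$ is the given klt family. By induction $(H_i,\Delta_i|_{H_i})$ is klt, so $(X_i,H_i+\Delta_i)$ is plt by (\ref{mmp.say}.1). Thus $H_i$ is its only divisor of discrepancy $\leq-1$.

The pairs $(X_j,H_j+\Delta_j)$ have the same discrepancies. So each $H_j$ is irreducible, reduced and not contained in $\Delta_j$, and both pairs are plt. Hence the $H_j$ are normal, and induction applies to $H_1\to H_2$.

It follows that both central fibers are irreducible, normal surfaces, not contained in the boundary, and klt with the restricted boundary. The $X_j$ are Cohen--Macaulay, hence flat over $T$. Finally, $h$ is finite over the generic point of the central fiber of $X_2$, so it is an isomorphism there. \qed

\medskip

Next comes the descent statement that we need.

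\begin{lem}\label{desc.lem}
Let $R\to A$ be a local homomorphism of Noetherian, local $\C$-algebras with residue field $\C$. Let $M$ be a finite $A$-module that is flat over $R$, and set $M_0:=M/\mm M$, where $\mm=\mm_R$. Let $T'\to\Spec R$ be projective with $H^0(T',\OO_{T'})=R$, and let $W$ be its reduced closed fiber.

Let $\mathcal Q$ be a coherent quotient of $M\otimes_R\OO_{T'}$ on $\Spec A\times_RT'$, flat over $T'$. Assume that its fiber is the same quotient $Q_0$ of $M_0$ at every closed point of $W$. Then $\mathcal Q=Q\otimes_R\OO_{T'}$ for an $R$-flat quotient $Q$ of $M$.
\end{lem}

Proof. The kernel of $M_0\otimes\OO_W\to\mathcal Q|_W$ maps to $0$ in the free $\OO_W$-module $Q_0\otimes\OO_W$, since it does so at every closed point. We get a surjection $\mathcal Q|_W\to Q_0\otimes\OO_W$ of flat sheaves that is an isomorphism on the closed fibers. Hence it is an isomorphism.

Choose $e_\alpha\in M$ lifting a $\C$-basis of $Q_0$. By flatness, the $e_\alpha$ form a basis of $\mathcal Q/\mm^k\mathcal Q$ over $\OO_{T'}/\mm^k\OO_{T'}$ for every $k$. Thus
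$$
H^0(\mathcal Q/\mm^k\mathcal Q)=\textstyle\bigoplus_\alpha H^0(\OO_{T'}/\mm^k\OO_{T'})\,e_\alpha .
$$
Set $Q:=H^0(\mathcal Q)$, a finite $A$-module. By the theorem on formal functions \cite[4.1.7]{EGA}, the maps
$$
Q/\mm^kQ\to H^0(\mathcal Q/\mm^k\mathcal Q)\quad\mbox{and}\quad R/\mm^k\to H^0(\OO_{T'}/\mm^k\OO_{T'})
$$
are isomorphisms of pro-systems. So the same holds for $\bigoplus_\alpha(R/\mm^k)e_\alpha\to Q/\mm^kQ$. In these last 2 systems, the $k$th term is the reduction modulo $\mm^k$ of every later term. Therefore the map is an isomorphism for each $k$.

Thus $Q$ is flat over $R$ by the local criterion, and $M\to Q$ is onto by Nakayama's lemma. The surjection $Q\otimes_R\OO_{T'}\to\mathcal Q$ of flat sheaves is an isomorphism over $W$, hence an isomorphism. \qed

\begin{thm}\label{flat.thm}
Let $(X,\Delta)\to T$ be a klt family over a normal germ, $p:X\to Z$ as in (\ref{cases.say}), and $L$ a Mumford divisor.
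\begin{enumerate}
\item $p_*\OO_X(L)$ is flat over $T$, and its fibers inject into $p_*\OO_{X_t}(L_t)$. In case {\rm(L)} they equal $\OO_{X_t}(L_t)$ wherever $L$ is $\Q$-Cartier.
\item In case {\rm(G)}, assume that $L_t$ is ample for general $t$. Then, in both cases, $\bigoplus_{m\geq0}p_*\OO_X(mL)$ is finitely generated. Its $\Proj$, denoted by $X^L$, is a klt family with the birational transform of $\Delta$. The map $X\dashrightarrow X^L$ is an isomorphism along the general fiber and at the generic point of $X_0$. The transform of $L$ is $\Q$-Cartier and ample over $Z$.
\end{enumerate}
In particular, every effective Mumford divisor is flat over $T$.
\end{thm}

Proof. {\it Smooth base.} We may assume that $p_*\OO_X(L)\neq0$. Take $p':X'\to Z$ as in (\ref{mmp.say}.3). It is connected to $X$ by a chain of crepant, birational morphisms, going in either direction. By (\ref{crep.lem}) all spaces in the chain are klt families, and they agree at the generic point of the central fiber.

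By (\ref{mmp.say}.2), $\OO_{X'}(L')$ is flat over $T$, with central fiber $\OO_{X'_0}(L'_0)$. Here $L'_0$ is nef over $Z$. Also, $X'_0$ is either a crepant model over $X_0$, or a klt Calabi--Yau pair with big boundary. Thus $R^ip'_*\OO_{X'_0}(L'_0)=0$ for $i>0$. By cohomology and base change, $p_*\OO_X(L)=p'_*\OO_{X'}(L')$ is flat over $T$, with central fiber
$$
N:=p'_*\OO_{X'_0}(L'_0).\eqno{(\ref{flat.thm}.3)}
$$
This injects into the meromorphic functions on $X_0$, so into $p_*\OO_{X_0}(L_0)$.

To treat the nearby fibers, choose an effective Mumford divisor $G$ such that $L+G$ is Cartier. We do this locally in case (L), and with $L+G$ sufficiently ample in case (G). Then $M:=p_*\OO_X(L+G)$ is flat and commutes with base change. Injectivity on the central fiber says that $M/p_*\OO_X(L)$ is flat, which gives injectivity on all fibers. The last claim of (1) follows from (\ref{mmp.say}.2).

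For (2), $X^L$ is the ample model of $L'$. In case (L), $X^L\to X$ is small, so its exceptional set has dimension $\leq\dim T$. This set has positive dimensional fibers over $X\setminus X^{\rm sm}$, hence it misses the general fiber. In particular, every Mumford divisor is $\Q$-Cartier along the general fiber. So in case (G) too, $X\dashrightarrow X^L$ is an isomorphism along the general fiber. The remaining claims follow by applying (\ref{crep.lem}) to $X'\to X^L$.

\smallskip

{\it Normal base.} Let $T'\to T$ be a projective resolution and $W$ its reduced central fiber. It is connected since $T$ is normal. The smooth case applies to $X_{T'}$ at each $w\in W$, and gives a subsheaf
$$
N_w\subset P:=p_*\OO_{X_0}(L_0).
$$
We claim that $N_w$ is independent of $w$.

Let $\tilde X_0\to X_0$ extract all divisors of discrepancy $\leq0$ (\ref{mmp.say}.4). It dominates the central fiber of every space in the above chain. By (\ref{flat.thm}.3), $N_w$ is cut out of $P$ by finitely many conditions $\operatorname{ord}_F\geq n_F$. Here $n_F\in\Z$, and $F$ is contracted somewhere in the chain, so it is a compact curve on $\tilde X_0$ with negative self-intersection. Thus there are only countably many possible $N_w$.

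On the other hand, the quotients $P/N_w$ are the fibers of a sheaf that is flat over $W$. It is also finite over $W$; in case (L) because it is supported on $\operatorname{Sing}X_0\times W$. So $w\mapsto N_w$ is a morphism from $W$ to a Grassmannian. Its image is connected and countable, hence a point. This proves the claim.

Now apply (\ref{desc.lem}) to $M$ and to the flat quotient of $M\otimes\OO_{T'}$ by $p_*\OO_{X_{T'}}(L_{T'})$. Here $R=\OO_{T,0}$, $A$ is a local ring of $Z$, and we view $T'$ as a projective $R$-scheme by GAGA. The kernel of $M\to Q$ consists of the sections that vanish along $G$, so it is $p_*\OO_X(L)$. Hence $p_*\OO_X(L)$ is flat over $T$, and it pulls back to $p_*\OO_{X_{T'}}(L_{T'})$. This gives (1).

The same holds for every $mL$. Surjectivity of the multiplication maps can be checked on the central fiber, so finite generation descends from $T'$ to $T$. Thus $X^L$ is flat over $T$ and $X^L\times_TT'=(X_{T'})^{L}$. In particular its fibers are normal, so $X^L$ is normal. The other claims of (2) now follow from the smooth case. \qed

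\begin{cor}\label{restr.cor}
Let $f:(X,\Delta)\to B$ be a klt family over a smooth germ and $T\subset B$ a normal subgerm. Let $L$ be a Mumford divisor on $X$ that is $\Q$-Cartier along $X_t$ for general $t\in T$.
\begin{enumerate}
\item $\OO_X(L)|_{X_T}=\OO_{X_T}(L_T)$. Thus, if $L_T$ is Cartier, then so is $L$.
\item In case {\rm(G)}, assume also that $H^i(X_t,\OO_{X_t}(L_t))=0$ for $i>0$ and general $t\in T$. Then $\bigl(f_*\OO_X(L)\bigr)|_T=f_*\OO_{X_T}(L_T)$.
\end{enumerate}
\end{cor}

Proof. By (\ref{flat.thm}.1), $F:=\OO_X(L)|_{X_T}$ is flat over $T$ with torsion free fibers, and the fibers are $S_2$ outside a nowhere dense subset $T_1\subset T$.

Let $x$ be a point of $\Spec$ of a local ring of $X_T$ that is not in $X_T^{\rm sm}$, and let $t$ be its image. Then
$$
\operatorname{depth}_xF=\operatorname{depth}_t\OO_T+\operatorname{depth}_xF_t .
$$
If $t\notin T_1$, the last term is $2$. If $t\in T_1$, both terms are $\geq1$. So $F$ is the push-forward of its restriction to $X_T^{\rm sm}$, giving the equality in (1). If $L_T$ is Cartier, then $\OO_X(L)$ has 1 local generator by Nakayama's lemma.

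In (2) both sides are locally free, and the natural map is injective on fibers, by (\ref{flat.thm}.1). It is an isomorphism at general $t$ by cohomology and base change. Hence it is an isomorphism. \qed

\section{Deformations with $\Q$-Cartier divisors}

\begin{say}[Deformation spaces]\label{Y.say}
Let $Y$ be a surface with quotient singularities $y_j$ and $-K_Y$ nef. We assume that either
\begin{itemize}
\item $Y\to S$ is a proper, birational morphism to a quotient singularity, or
\item $Y$ is projective and $-K_Y$ is big.
\end{itemize}
In both cases $H^i(Y,\OO_Y)=0$ for $i>0$. Also $H^2(Y,T_Y)=0$; for dimension reasons in the first case and by \cite[3.1]{HP} in the second. Thus there is a versal deformation space $\Def(Y)$, and the restriction
$$
\Def(Y)\to\textstyle\prod_j\Def(Y,y_j)\quad\mbox{is smooth;}\eqno{(\ref{Y.say}.1)}
$$
see \cite{Bin}, \cite[11.4]{KM-flips} and \cite[6.4]{Wahl}. In the first case, every deformation of $Y$ contracts to a deformation of $S$, compatibly with base change \cite[11.4]{KM-flips}. Line bundles on $Y$ extend to its deformations, so these are projective over a Stein germ.
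\end{say}

\begin{lem}\label{glue.lem}
Let $\bY\to T$ be a KSB deformation of $Y$ over a normal germ. Let $L_0$ be a Weil divisor on $Y$ that extends, locally at every point, to a $\Q$-Cartier Mumford divisor. Then there is a $\Q$-Cartier Mumford divisor $L$ on $\bY$ with $L|_Y\sim L_0$. It is unique up to linear equivalence.
\end{lem}

Proof. Let $L',L''$ be local extensions. By (\ref{flat.thm}.1), $\OO(L'-L'')$ restricts to $\OO_Y$, so it is free. Hence $\OO(L')\cong\OO(L'')$ by an isomorphism that is the identity on $Y$. This isomorphism is unique up to $1+\mm\OO_{\bY}$, and the logarithm identifies the latter sheaf with $\mm\OO_{\bY}$ along $Y$.

So the obstruction to gluing lies in $H^2(\bY,\mm\OO_{\bY})$, and the gluings form a torsor under $H^1(\bY,\mm\OO_{\bY})$. Both groups vanish, since $H^i(Y,\OO_Y)=0$ for $i>0$. The glued sheaf has a meromorphic section that generates it at the generic point of $Y$. Its divisor is $L$. \qed

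\begin{prop}\label{ext.prop}
Let $Y$ be as in (\ref{Y.say}), $B$ a smooth germ and $T\subset B$ a normal subgerm. Let $\bY\to T$ be a KSB deformation of $Y$, and $L_i$ finitely many $\Q$-Cartier Mumford divisors on it.
\begin{enumerate}
\item $\bY$ extends to a KSB deformation $\bY_B\to B$ that has $\Q$-Cartier Mumford divisors $L_{i,B}$ with $L_{i,B}|_{\bY}\sim L_i$.
\item There is a $\Theta$ such that $(\bY_B,\Theta)\to B$ is a klt family and $K_{\bY_B/B}+\Theta\sim_{\Q}0$.
\item Suppose that such data are given over $T_1,T_2\subset B$, with the same $Y$ and $L_i|_Y$, and that $T_1\cap T_2=\{0\}$ as a scheme. Then they have a common extension as in {\rm(1--2)}.
\end{enumerate}
\end{prop}

Proof. Fix $y_j$. The classes of $K_{\bY/T}$ and the $L_i$ generate a finite subgroup $\Lambda$ of the local class group of $(\bY,y_j)$. By (\ref{flat.thm}.1) the corresponding sheaves are flat with reflexive fibers. In particular, $\Lambda$ injects into the class group of $(Y,y_j)$.

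The sum of these sheaves defines a cover of $(\bY,y_j)$ with Galois group $\Gamma:=\operatorname{Hom}(\Lambda,\C^*)$. It is flat over $T$. Its central fiber $\hat Y_j$ is a quotient singularity with trivial canonical class, so it is smooth or Du~Val. By \cite{Rim}, the cover is induced by a morphism $T\to\Def(\hat Y_j)^\Gamma$.

The target is smooth, so this morphism extends to $B$. Dividing by $\Gamma$, we extend $(\bY,y_j)$ to a KSB deformation over $B$, in which the classes in $\Lambda$ stay $\Q$-Cartier.

Now let $\phi:T\to\Def(Y)$ induce $\bY$. By versality, each composite $T\to\Def(Y,y_j)$ extends to a morphism on $B$ that induces the local deformation just constructed. By (\ref{Y.say}.1) these lift to an extension $B\to\Def(Y)$ of $\phi$. This gives $\bY_B$. The existence part of (\ref{glue.lem}) gives the $L_{i,B}$, and its uniqueness part shows that $L_{i,B}|_{\bY}\sim L_i$.

For (2), $-K_Y$ is semiample by the base point free theorem. Take a general $C\in|-mK_Y|$ for a sufficiently divisible $m>1$. Then $(Y,\frac1mC)$ is klt. Since $H^1(Y,\OO_Y(-mK_Y))=0$, $C$ lifts to $C_B\in|-mK_{\bY_B/B}|$. Set $\Theta:=\frac1mC_B$.

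In (3), morphisms and deformations over $T_1$ and $T_2$ that agree over $0$ glue to ones over $T_1\cup T_2$. We argue as above with $T_1\cup T_2$ in place of $T$. \qed

\section{Extending the boundary}

\begin{defn}\label{anti.defn}
Let $(X,\sum_{i=1}^ra_iD_i)\to T$ be a klt family over a normal germ. Apply case (L) of (\ref{flat.thm}.2) to $-K_{X/T}$, and then successively to the transforms of $D_1,\dots,D_r$. We get a small morphism $\bY\to X$, the {\it anticanonical modification.}

It is an isomorphism over $X^{\rm sm}$ and along the general fiber. On $\bY$, the canonical class and the transforms of the $D_i$ are $\Q$-Cartier, and $-K_{\bY/T}$ is nef over $X$. We call its central fiber $(Y,D_{1,Y},\dots,D_{r,Y})$, with its morphism to $X_0$, the {\it type} of the family.
\end{defn}

\begin{say}[Proof of the first claim of Theorem~\ref{main.thm}]\label{main.pf}
Let $(\bS,\sum a_i\bD_i)\to T$ be a KSBA deformation and $\bY\to\bS$ its anticanonical modification. Apply (\ref{ext.prop}) to $\bY$ and the transforms of the $\bD_i$. We get $\bY_B$, $L_{i,B}$ and $\Theta$.

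By (\ref{Y.say}) there is a contraction $\pi:\bY_B\to\bS_B$ to a deformation of $S$ that restricts to $\bS$ over $T$. By (\ref{crep.lem}), $(\bS_B,\pi_*\Theta)\to B$ is a klt family.

For general $t\in T$, $\pi$ is an isomorphism on the fiber over $t$, hence near it. So $K_{\bS_B/B}$ and the $M_i:=\pi_*L_{i,B}$ are $\Q$-Cartier along this fiber. By (\ref{restr.cor}.1),
$$
\OO_{\bS_B}(M_i)|_{\bS}\cong\OO_{\bS}(\bD_i).\eqno{(\ref{main.pf}.1)}
$$
Since $\bS_B$ is a germ, the section that defines $\bD_i$ lifts. This gives effective Mumford divisors $\bD_{i,B}\sim M_i$ that restrict to the $\bD_i$.

Let $(a'_i)$ be any rational vector for which $K_{\bS/T}+\sum a'_i\bD_i$ is $\Q$-Cartier. Applying (\ref{restr.cor}.1) to a multiple shows that $K_{\bS_B/B}+\sum a'_i\bD_{i,B}$ is $\Q$-Cartier. Since $(a_i)$ is a convex combination of such vectors, $(\bS_B,\sum a_i\bD_{i,B})$ is a KSBA deformation. \qed
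\end{say}

\begin{cor}\label{comp.cor}
Two KSBA smoothings of a klt surface germ $(S,\sum a_iD_i)$ are in the same component iff they have the same type. There are only finitely many types.
\end{cor}

Proof. If one smoothing is a pull-back of another, then each step of the anticanonical modification pulls back to a small morphism with the same ampleness property. Such a morphism is unique, so the types agree.

Conversely, take smoothings over $T_1$ and $T_2$ of the same type. Embed $T_1$ and $T_2$ into complementary linear subspaces of a smooth germ $B$, and run (\ref{main.pf}) using (\ref{ext.prop}.3). Then (\ref{main.pf}.1) holds over both $T_1$ and $T_2$.

The 2 sections that define the $i$th boundary divisor have the same zeros on $S$. The central fiber of $\OO_{\bS_B}(M_i)$ is torsion free, so they agree in it after we multiply one by a unit. The ideals of $T_1$ and $T_2$ add up to $\mm_B$, so the sections have a common lift. Thus both smoothings are restrictions of one over $B$.

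Finally, $(Y,\sum a_iD_{i,Y})$ is a crepant model of $(S,\sum a_iD_i)$ with effective boundary. By (\ref{mmp.say}.4) there are finitely many such $Y$, and the coefficients of $D_{i,Y}$ are integers in $[0,1/a_i)$. \qed

\begin{say}[Versal deformations]\label{versal.say}
A KSBA deformation over a reduced germ $V$ is {\it versal} if the following holds. Given reduced germs $T\subset B$ and a KSBA deformation over $B$, every $T\to V$ that induces its restriction extends to a $B\to V$ that induces it.

Let $T\to V_1$ be the normalization of an irreducible component $V_1\subset V$. Embed $T$ into a smooth germ $B$ with the same tangent space. By (\ref{main.pf}) and versality, $T\to V$ extends to $B\to V$. Since $B$ is irreducible and its image contains $V_1$, the image is $V_1$. Since $B$ is normal, the morphism lifts to $\rho:B\to T$, and $\rho|_T$ is the identity.

Then $B\to T\subset B$ is the identity on the tangent space, so it is an automorphism. Thus $T=B$. This completes the proof of Theorem~\ref{main.thm}.

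Similarly, let $V_1,V_2\subset V$ be smoothing components whose normalizations have the same type. Versality, applied to $T_1\cup T_2\subset B$ in the proof of (\ref{comp.cor}), shows that $V_1=V_2$. So our smoothing components are those of $V$.
\end{say}

For the global case we need the following vanishing.

\begin{lem}\label{van.lem}
Let $X$ be a projective surface with quotient singularities and $-K_X$ ample. If $C\subset X$ is a reduced curve, then $H^i(X,\OO_X(C))=0$ for $i>0$.
\end{lem}

Proof. By duality we need $H^i(X,\OO_X(K_X-C))=0$ for $i=0,1$. Since $H^0$ and $H^1$ of $\OO_X(K_X)$ vanish, it is enough to show that $\OO_X(K_X)/\OO_X(K_X-C)$ has no sections. This is a torsion free sheaf on $C$. If $mK_X$ is Cartier, then the $m$th power of a nonzero section is a nonzero section of $\OO_X(mK_X)|_C$. This is impossible, since the latter has negative degree on every component of $C$. \qed

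\begin{say}[Proof of Theorem~\ref{fano.thm}]
The smooth charts of $\mathcal M$ are versal. By the argument of (\ref{versal.say}), it suffices to prove the following.

\medskip

{\it Claim.} Let $(X,\Delta)\to T$ be a projective klt family over a normal germ. Assume that $-(K_{X/T}+\Delta)$ is ample, and that $-K_{X_t}$ is ample for general $t$. Then the family extends to every smooth germ $B\supset T$.

\medskip

Adding a general ample $\R$-divisor to $\Delta$ puts us in case (G). Apply (\ref{flat.thm}.2) to $-K_{X/T}$. We get a family with ample anticanonical class.

Let $C_k$ be the irreducible components of $\Delta$, and $H$ an ample, Cartier, Mumford divisor on $X$. Apply case (L) of (\ref{flat.thm}.2) successively to their transforms. The result is a KSB deformation $\bY\to T$ whose central fiber has nef and big anticanonical class. It agrees with $X$ in codimension 1 and along the general fiber. The transforms of $H$ and the $C_k$ are $\Q$-Cartier on $\bY$.

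By (\ref{ext.prop}) we get $(\bY_B,\Theta)$, which is in case (G), and $\Q$-Cartier classes $H_B$ and $C_{k,B}$. For general $t\in T$, the curves $C_{k,t}$ are reduced. So the vanishing assumption of (\ref{restr.cor}.2) holds for the $C_{k,B}$ by (\ref{van.lem}). It holds for $mH_B$, $m\geq0$, by Kawamata--Viehweg vanishing.

Thus we may choose the $C_{k,B}$ to be effective divisors that restrict to the transforms of the $C_k$. Moreover,
$$
\textstyle\bigl(\bigoplus_mH^0(\bY_B,\OO(mH_B))\bigr)\otimes\OO_T=\bigoplus_mH^0(X,\OO_X(mH)).
$$
The divisor $H_B$ is ample on the fiber over a general $t\in T$, hence on the general fiber over $B$. So (\ref{flat.thm}.2) gives a klt family $X_B:=(\bY_B)^{H_B}$, and it restricts to $X$ over $T$.

The map $\bY_B\dashrightarrow X_B$ is an isomorphism near the fiber over a general $t\in T$. Hence the transforms of the $C_{k,B}$ are Mumford divisors on $X_B$ that restrict to the $C_k$. They, and $K_{X_B/B}$, are $\Q$-Cartier along that fiber. Each $D_i$ is a sum of the $C_k$, so it extends as well. As in (\ref{main.pf}), $K_{X_B/B}+\Delta_B$ is $\R$-Cartier by (\ref{restr.cor}.1). \qed
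\end{say}

\section{Smoothing components}

\begin{say}[KSB smoothings]\label{T.say}
Let $\bY$ be a 1-parameter KSB smoothing of a quotient singularity $(Y,y)$. Then $(Y,y)$ is a T-singularity, and every T-singularity has such a smoothing \cite[3.10]{KSB}.

The index one cover of $\bY$ is smooth or an isolated 3-fold hypersurface singularity, so its link is simply connected. Thus every $\Q$-Cartier $\Z$-divisor on $\bY$ becomes Cartier on this cover. That is, it is locally linearly equivalent to a multiple of $K_{\bY}$.
\end{say}

\begin{lem}\label{min.lem}
Let $Y\to S$ be an anti-P-modification, $\bY$ a 1-parameter KSB smoothing of $Y$, and $\bY\to\bS$ its contraction. Then $\bS$ is a smoothing of $S$. The morphism $\bY\to\bS$ is small iff $Y$ is minimal.
\end{lem}

Proof. Since $-K_{\bY}$ is ample over $\bS$, the exceptional curves of $\bY_t\to\bS_t$ are $(-1)$-curves for $t\neq0$. They are disjoint by negative definiteness. So $\bS_t$ is smooth.

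After a base change, $\bY$ is the contraction of a KSB smoothing $\bY^M$ of $Y^M$ with the same general fiber \cite{BC}. The singularities of $\bY^M$ have the form $(xy=z^n+t^k)/\frac1n(1,-1,a,0)$. The group permutes the factors of $z^n+t^k$ transitively, so $\bY^M$ is $\Q$-factorial.

Suppose that $\bY\to\bS$ is not small. After a further base change, a $(-1)$-curve sweeps out a divisor on $\bY^M$. Its restriction $C$ to $Y^M$ satisfies $(C^2)=(K\cdot C)=-1$, and is locally a multiple of $K$ by (\ref{T.say}). So $Y$ is not minimal.

Conversely, suppose that $\pi:\bY^M\to\bS$ is small, and that $C$ is as in (\ref{antiP.defn}). By (\ref{glue.lem}), the class of $C$ extends to a $\Q$-Cartier divisor $L$ on $\bY^M$. The sheaf $R:=R^1\pi_*\OO(L)$ has finite length, and we have an exact sequence
$$
0\to\OO_{\bS}(\pi_*L)|_S\to\pi_*\OO_{Y^M}(C)\to R\stackrel{t}{\to}R\to R^1\pi_*\OO_{Y^M}(C)\to0 .
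$$
So the colength of $\OO_{\bS}(\pi_*L)|_S$ in $\OO_S$ equals
$$
\dim\bigl(\OO_S/\pi_*\OO_{Y^M}(C)\bigr)+\dim R^1\pi_*\OO_{Y^M}(C)=-\tfrac12\bigl(C\cdot(C-K)\bigr)=0 .
$$
This is Riemann--Roch. There are no local correction terms, since the multiples of $K$ extend to a KSB smoothing of a T-singularity. Thus $\pi_*L$ is Cartier, and $L$ is its pull-back. This contradicts $(C^2)=-1$. \qed

\begin{say}[Proof of Theorem~\ref{comp.thm}]\label{comp.pf}
Take a smoothing of $(S,dD)$. By (\ref{comp.cor}), its type $(Y,D_Y)$ is unchanged if we restrict to a general arc. Once $K$ is $\Q$-Cartier, so is the boundary. Hence (\ref{anti.defn}) has only 1 nontrivial step, and $-K_Y$ is ample. The modification is small, so it is crepant, which gives (\ref{antiP.defn}.2). The other conditions of (\ref{antiP.defn}) follow from (\ref{T.say}), and $Y$ is minimal by (\ref{min.lem}).

Conversely, let $Y\to S$ be an anti-P-modification. By (\ref{Y.say}.1) it has a 1-parameter KSB smoothing $\bY$. By (\ref{antiP.defn}.3) and (\ref{glue.lem}), the class of $D_Y$ extends to a $\Q$-Cartier class on $\bY$. Since $D_Y-K_Y\equiv-(1+\frac1d)K_Y$ is ample, $H^1(Y,\OO_Y(D_Y))=0$. So $D_Y$ lifts to an effective, $\Q$-Cartier divisor $\bD_Y$.

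If $Y=S$, this is a KSBA smoothing. Otherwise $d$ is rational. A multiple of $K_{\bY}+d\bD_Y$ is then Cartier and trivial on $Y$, hence trivial by (\ref{glue.lem}). So the contraction $(\bS,d\bD)$ is a KSBA deformation, and it is a smoothing by (\ref{min.lem}).

If $Y$ is minimal, then $\bY\to\bS$ is small, so this smoothing has type $(Y,D_Y)$. Thus the types of smoothings are exactly the minimal anti-P-modifications. We conclude by (\ref{comp.cor}). \qed
\end{say}

\section{Examples and large coefficients}

In the next 2 examples $S:=\C^2/\frac13(1,1)$. Its minimal resolution $S^{\rm m}$ is the total space of $\OO_{\PP^1}(-3)$, with zero section $E$. A {\it ruling} is the image of a fiber.

\begin{exmp}\label{many.exmp}
Let $D$ be a sum of $2m-1$ distinct rulings $D_j$, and set $d=\frac1{m+1}$. The log discrepancy of $E$ is $\frac1{m+1}$, and that of each $D_j$ is $\frac m{m+1}$. So the exceptional divisors of discrepancy $\leq0$ are $E$ and the curves $F_j$ obtained by blowing up $E\cap D_j$. Each $F_j$ has discrepancy $0$.

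If $-K_Y$ is ample, then $E$ does not appear on $Y$. Extracting $k$ of the $F_j$ leaves the singularity $\C^2/\frac1{3+k}(1,1)$, which is a T-singularity only for $k=1$.

Let $Y_j$ extract $F_j$ alone. Then $(K\cdot F_j)=-\frac12$ and $(F_j^2)=-\frac34$. At the singular point, $D_Y$ has class $2m-2$ in $\Z/4$, and $K$ has class $2$. No integral multiple of $F_j$ has square $-1$. So $Y_j$ is a minimal anti-P-modification, and $(S,dD)$ has exactly $2m-1$ smoothing components.

Now view $D$ as a sum of rulings on $\PP(1,1,3)$, which gives a log Fano pair. The projective $Y_j$ have ample anticanonical class, so $D_Y$ lifts to their KSB smoothings by (\ref{glue.lem}) and (\ref{van.lem}). Contracting $F_j$ as in (\ref{comp.pf}) gives smoothings of $2m-1$ different types. So $\mathcal M$ has at least $2m-1$ branches at this point.
\end{exmp}

\begin{exmp}\label{lc.exmp}
Let $D$ be a sum of 4 distinct rulings, given by $g\in H^0(\PP^1,\OO(4))$. Then $(S,\frac12D)$ is lc but not klt. We show that Theorem~\ref{main.thm} fails for it.

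We have $\Def(S)=\Def(S^{\rm m})=H^1(\PP^1,\OO(-3))\cong\C^2$. If $y$ is the fiber coordinate, then a cocycle $\xi$ reglues the 2 standard charts by $y\mapsto y+\xi$. Let $\mathcal L$ be the pull-back of $\OO_{\PP^1}(-2)$. Then $\mathcal L\cong\omega^{-2}$, and
$$
H^1(S^{\rm m},\mathcal L)=\textstyle\bigoplus_{j\geq0}H^1(\PP^1,\OO(3j-2))\,y^j=H^1(\PP^1,\OO(-2))=\C\cdot\kappa .
$$
The crepant boundary on $S^{\rm m}$ is half the divisor of the section $gy^2$ of $\mathcal L$.

Try to deform this section as $gy^2+g_1y+g_0$ in each chart. Since $H^1(\OO(1))=0$, we can solve for $g_1$ linearly in $\xi$, and then add any $h\in H^0(\OO(1))$. The obstruction to finding $g_0$ is $q\kappa$, where
$$
q=\langle\xi,h\rangle+(\mbox{a quadratic form in }\xi),
$$
and $\langle\ ,\ \rangle$ is the Serre duality pairing. So $q$ is a nondegenerate quadratic form on $B:=\C^4_{\xi,h}$, and $T:=(q=0)$ is normal. Contracting, we get a KSBA deformation of $(S,\frac12D)$ over $T$.

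Suppose that it extends to $B$. The deformation of $S$ is then given by $\xi+q\eta$ for some $\eta:B\to\C^2$. On its simultaneous resolution, the birational transform of the boundary gives a section of $\mathcal L$ that extends ours, after we multiply by a unit. In each chart, it differs from the above expression by a multiple of $q$.

Divide the gluing equation by $q$ and restrict to $S^{\rm m}$. We get that $\kappa+2\eta(0)gy=0$ in $H^1(S^{\rm m},\mathcal L)$. The second term lies in $H^1(\OO(1))\,y=0$, a contradiction.
\end{exmp}

For $d>\frac12$ the list of smoothable pairs is short, even without the klt assumption. The next result confirms that the examples of \cite[Sec.8]{Kol} account for all smoothings in which $K$ is not $\Q$-Cartier. We label the exceptional curves of the minimal resolution by the negatives of their self-intersections, and write $\bullet$ for the transform of $D$.

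\begin{prop}\label{half.prop}
Let $(S,dD)$ be an lc surface germ with $D\neq0$ and $\frac12<d<1$. It has a KSBA smoothing iff one of the following holds.
\begin{enumerate}
\item $S$ is a T-singularity and $D$ is linearly equivalent to a multiple of $K_S$.
\item The dual graph is $\bullet-c_1-\cdots-c_s$, the first $s-1\geq0$ curves contract to a T-singularity, and $d=\frac{k}{k+1}$. Here $k$ is the degree of $K$ on the last curve after this contraction.
\end{enumerate}
\end{prop}

Proof. Take a 1-parameter smoothing. By \cite[3.5]{KSB} and \cite[Sec.8]{Kol}, it has a small modification on which $K$ is $\Q$-Cartier and relatively ample. Its central fiber $(Y,dD_Y)$ is a crepant model of $(S,dD)$, and $D_Y$ is reduced and contains every exceptional curve. By (\ref{T.say}), $Y$ has T-singularities and $D_Y$ is locally a multiple of $K_Y$. If $Y=S$, we get (1).

Otherwise let $E\cong\PP^1$ be an exceptional curve. By adjunction,
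$$
-2+\deg\Diff_E(D_Y-E)=\bigl((K_Y+D_Y)\cdot E\bigr)=(1-\tfrac1d)(K_Y\cdot E)<0.\eqno{(\ref{half.prop}.3)}
$$
The different has coefficient $\geq1$ at the points where $(Y,D_Y)$ is not plt, so there is at most 1 such point on $E$. Since $D_Y$ is connected, all of its components pass through a single point $y$. The coefficient of the different at $y$ lies in $[1,2)$.

At the other points of $E$ the pair is plt, so $E$ generates the local class group. At a singular T-point $K_Y$ does not generate it. Hence $y$ is the only possible singularity of $Y$.

We claim that $K_Y+D_Y$ is Cartier at $y$. This is clear if $y$ is smooth or Du~Val. Otherwise write $(Y,y)=\C^2_{uv}/\frac1{rn^2}(1,arn-1)$ and $D_Y=(\phi=0)$. Since $D_Y$ is a multiple of $K_Y$, the semi-invariant $\phi$ is a series in $uv,u^{rn},v^{rn}$. It has multiplicity $\leq3$, since $(Y,dD_Y)$ is lc and $d>\frac12$.

If $\phi$ has the weight of $uv$, the claim holds. If not, then $\phi$ contains $u^{rn}$ or $v^{rn}$, and $rn\leq3$. For $\frac14(1,1)$ both of these have the weight of $uv$. This leaves $\frac19(1,2)$, with $\phi$ of weight $6$. Every monomial $u^iv^j$ of $\phi$ then has $i+2j\geq6$. So the log canonical threshold of $\phi$ is $\leq\frac12$, a contradiction.

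The coefficient at $y$ is thus an integer, hence it is $1$. So $(Y,D_Y)$ is lc at $y$. Since $D_Y$ has at least 2 branches there, the pair is a cyclic quotient of $\bigl(\C^2,(uv=0)\bigr)$. Therefore $E$ is the only exceptional curve and $D$ is irreducible. Now (\ref{half.prop}.3) reads $-1=(1-\frac1d)k$. In particular $k>1$, so $E$ appears on the minimal resolution of $S$. This gives (2).

Conversely, in case (1), $D$ lifts to a $\Q$-Cartier divisor on any KSB smoothing of $S$. In case (2), $D_Y$ is the toric boundary at $y$. Smooth the surface and this node together, keeping $K$ and the boundary $\Q$-Cartier. By \cite[Secs.7--8]{Kol} this extends to $(Y,D_Y)$ and contracts to a KSBA deformation of $(S,dD)$. A compact curve in the general fiber would be $K$-positive, hence contained in the boundary. But the boundary is now irreducible and not compact. So we have a smoothing. \qed

\end{document}
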